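\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\begin{document}
\title{Spin diffusion and non--Gaussian transfer in the easy--axis Landau--Lifshitz chain from $2\times2$ Lax matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The easy--axis Landau--Lifshitz chain in discrete space--time is defined by re--factorization of $2\times2$ Lax matrices of first degree. It is studied here at infinite temperature and zero field, for every anisotropy and time step. The magnetization profile at time $t$ is shown to be, up to a small error, a random translate of the initial one. The translation is asymptotically Brownian, with an explicit diffusion constant. Consequently the spin correlation function converges weakly to the heat kernel, and the transferred magnetization divided by $t^{1/4}$ converges to the conjectured non--Gaussian M--Wright law.
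\end{abstract}

\section{Introduction}

Sklyanin's lattice Landau--Lifshitz magnet \cite{SKL,FT} is the classical counterpart of the XXZ chain. Prosen and \v Zunkovi\v c \cite{PZ} found numerically that with an easy axis its magnetization spreads diffusively, although the system is integrable. An integrable version in discrete time was constructed in \cite{KIPP}. Simulations of it \cite{KIP} showed that the magnetization transferred across a bond has variance of order $t^{1/2}$ but is not Gaussian. Its limit law is conjectured to be that of a Brownian motion at an independent Gaussian time, the M--Wright law \cite{GMVK,KSIP}. Generalized hydrodynamics predicts both the diffusion constant \cite{GV,BKI} and this law \cite{YKBI}. Microscopic derivations exist for models whose dynamics conserves the spin pattern exactly, such as a cellular automaton \cite{KSPIP} and the strong--anisotropy limit of the XXZ chain \cite{IKFS}. There are also general lower bounds on diffusion constants \cite{P}. As far as we know, at finite anisotropy neither the diffusive scaling nor the limit law has been proved.

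We prove both for the chain of \cite{KIPP}. Our starting point is the idea of Kouloukas and Papageorgiou \cite{KP}: a product of first--degree Lax matrices can be re--factorized uniquely once the determinants of the factors are prescribed, and the resulting Yang--Baxter map is symplectic on the level sets of the Casimirs of the Sklyanin bracket. We apply it also to auxiliary factors, and we let the Casimirs of two factors collide.

Some other ideas are borrowed. The martingale correction in section 3 is that of Benoist and Quint \cite{BQ}. Proposition \ref{fusion} is a classical form of the fusion relation for transfer matrices, and was suggested by the differential equations for Hecke operators in \cite{EFK}. The comparison in section 5 is modelled on Kruzhkov's entropy inequalities \cite{KR}. It plays the role that the tracking of quasiparticles has in the work of Aggarwal and Nicoletti \cite{AN} on Gaussian fluctuations in the Toda lattice.

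Section 2 defines the chain and states the result. In section 3 we compute the means and covariances of the growth rates of products of Lax matrices, using an identity proved in the appendix. Section 4 reduces the evolution of the magnetization to a random shift, and section 5 finds the law of this shift. Section 6 lists what remains open.

\section{Lax Matrices and the Spin Chain}

Points of the upper half--plane are written $\zeta=\lambda+iy$ and $\mu=a+ib$. Functions of period $\pi$ are regarded as functions on $\cH=\{y>0\}/\pi\mathbb Z$. Unmarked integrals are over $\cH$ with respect to area, and $\Delta$ is the Euclidean Laplacian.

For a unit vector $S\in\mathbb R^3$ with third component $S^3$ and azimuth $\phi$, put $A=bS^3$, $w=e^{i\phi}(\sinh^2b-\sinh^2A)^{1/2}$ and
$$
L_\mu(S;\zeta)=\begin{pmatrix}\sin(\zeta-a+iA)&w\\-\bar w&\sin(\zeta-a-iA)\end{pmatrix}.
$$
Up to a scalar and a diagonal conjugation this is a polynomial of first degree in $e^{2i\zeta}$. Let $\sigma_j$ be the Pauli matrices, and let $\cP_n$ be the finite--dimensional real space of entire matrix functions with
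$$
\overline{M(\bar\zeta)}=\sigma_2M(\zeta)\sigma_2,\quad M(\zeta+\pi)=(-1)^n\sigma_3M(\zeta)\sigma_3,\quad M=O(e^{n|y|}).
$$
Comparing Fourier coefficients shows that the $L_\mu(S)$ are exactly the $L\in\cP_1$ such that, for some real $A$,
\begin{equation}\label{char}
\det L=\sin(\zeta-\mu)\sin(\zeta-\bar\mu),\qquad
\lim_{y\to+\infty}\frac{L}{\sin(\zeta-a)}=\mathrm{diag}(e^A,e^{-A}).
\end{equation}
The adjugate of $L_\mu(S)$ is $L_\mu(-S)$. At $\zeta=\mu$ we have
\begin{equation}\label{rank}
L_\mu(S;\mu)=i\,vv^*,\qquad v=v_b(S)=\bigl(\sqrt{\sinh(b+A)},\ ie^{-i\phi}\sqrt{\sinh(b-A)}\bigr)^T.
\end{equation}
The map $S\mapsto[v_b(S)]$ is a diffeomorphism onto $\mathbb{CP}^1$, and $v_b(-S)\perp v_b(S)$.

We give the sphere the bracket $\{A,\phi\}=1$. Then $\{A,w\}=iw$ and $\{w,\bar w\}=i\sinh2A$, which is Sklyanin's relation \cite{SKL,FT}
\begin{equation}\label{skl}
\{L(\zeta)\overset{\otimes}{,}L(\zeta')\}=[r(\zeta-\zeta'),L(\zeta)\otimes L(\zeta')]
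\end{equation}
with $r(z)=-(\sigma_1\otimes\sigma_1+\sigma_2\otimes\sigma_2+\cos z\,\sigma_3\otimes\sigma_3)/(2\sin z)$. Since $r$ does not depend on $\mu$, products of Lax matrices of different spins also satisfy (\ref{skl}). The next proposition is the trigonometric form of the construction in \cite{KP}.

\begin{prop}\label{refac}
Let $\mu-\nu\notin\pi\mathbb Z$. For all $S_1,S_2$ there are unique $S_1',S_2'$ with
\begin{equation}\label{fact}
L_\nu(S_2)L_\mu(S_1)=L_\mu(S_2')L_\nu(S_1').
\end{equation}
The map $(S_1,S_2)\mapsto(S_1',S_2')$ is a diffeomorphism. It preserves $A_1+A_2$ and the uniform product measure.
\end{prop}

\begin{proof}
The left side $M$ has rank one at $\zeta=\nu$. We must have $\ker L_\nu(S_1';\nu)=\ker M(\nu)$, and by (\ref{rank}) this determines $S_1'$ smoothly. With this choice $ML_\nu(S_1')^{-1}$ has no pole at $\nu$, and by symmetry no pole at all. It lies in $\cP_1$ and satisfies (\ref{char}) with $A=A_1+A_2-A_1'$, so it equals some $L_\mu(S_2')$.

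The two sides of (\ref{fact}) are thus embeddings into $\cP_2$ with the same image. Both induce the bracket (\ref{skl}) on it. Hence the map is symplectic and preserves the normalized Liouville measure.
\end{proof}

Fix an anisotropy $\rho>0$ and a time step $0<\tau<\pi/2$, and put $\mu_\pm=\pm\tau+i\rho$. Orient the edges of $\mathbb Z^2$ to the right and upwards. Horizontal edges carry the parameter $\mu_-$ and vertical edges $\mu_+$. The vertex at position $x$ and time $t$ is $(\lceil x/2\rceil-t,\lfloor x/2\rfloor+t)$, so that each time corresponds to a staircase.

We put independent uniform spins on the staircase $t=0$. All other spins are determined by requiring (\ref{fact}) on every face, with $S_1,S_2,S_1',S_2'$ on the bottom, right, left and top edges. This is the easy--axis chain of \cite{KIPP}, up to normalization, at infinite temperature. One unit of time consists of two layers of two--spin maps.

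The product of the Lax matrices along a lattice path, with later factors on the left and inverses for reversed edges, depends only on the endpoints. We call it the \emph{holonomy}. There is likewise a height function $h(x,t)$, with $h(0,0)=0$, whose increment along each edge is $S^3$. The magnetization transferred from left to right across the origin is $J(t)=-h(0,t)$.

Let $Q(p)=\frac p2\log\frac{p+1}{p-1}-1$ be the Legendre function $Q_1$, and put
$$
\Gamma(\mu,\zeta)=\sum_{k\in\mathbb Z}Q\Bigl(\frac{(\lambda-a-k\pi)^2+y^2+b^2}{2by}\Bigr),\qquad V=\frac2{y^2}.
$$
This is a periodized resolvent kernel of the hyperbolic plane. It is symmetric, and
\begin{equation}\label{green}
(V-\Delta)\Gamma(\mu,\cdot)=2\pi\delta_\mu,\qquad
0<\Gamma(\mu,\zeta)\le G(\mu,\zeta):=\log\Bigl|\frac{\sin(\zeta-\bar\mu)}{\sin(\zeta-\mu)}\Bigr|.
\end{equation}
We write
$$
\gamma_\pm=\Gamma(\mu_\pm,\cdot),\qquad\gamma=\tfrac12(\gamma_++\gamma_-),\qquad m=\gamma_+-\gamma_-.
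$$
Separation of variables in (\ref{green}) gives, for $y\ge\rho+1$,
\begin{equation}\label{large}
\gamma_\pm=\frac{2\rho^2}{3y}+O(e^{-2y}),
\end{equation}
where the error has mean zero in $\lambda$. Hence the constant
\begin{equation}\label{D}
D=\frac1{\pi\rho^4}\int_0^\infty\!\!\int_0^\pi y^2\,|\gamma_+-\gamma_-|\,d\lambda\,dy
\end{equation}
is finite. It is positive because $\gamma_+$ and $\gamma_-$ have different poles.

\begin{thm}\label{main}
Let $W$ and $W'$ be independent standard Brownian motions, with $W$ two--sided. As $T\to\infty$,
$$
T^{-1/4}\,h\bigl(2\lfloor z\sqrt T/2\rfloor,\lfloor\alpha T\rfloor\bigr)\longrightarrow
\frac1{\sqrt3}\,W\bigl(z+\sqrt{2D}\,W'(\alpha)\bigr),\qquad z\in\mathbb R,\ \alpha\ge0,
$$
in finite--dimensional distributions. The absolute moments of order less than four also converge.
\end{thm}

Let $C(n,t)=\E\bigl[(h(2n+2,t)-h(2n,t))\,h(2,0)\bigr]$ be the correlation function of the magnetization of two--site cells.

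\begin{corollary}\label{cor}
Let $N_1,N_2$ be independent standard normal variables. Then $t^{-1/4}J(t)$ converges in law to $3^{-1/2}(2D)^{1/4}|N_1|^{1/2}N_2$, and $\E J(t)^2\sim\frac23\sqrt{Dt/\pi}$. For every $F\in C_c^\infty(\mathbb R)$,
$$
\sum_nC(n,t)\,F(2n/\sqrt t)\longrightarrow\frac23\int_{\mathbb R}F(z)\,\frac{e^{-z^2/4D}}{\sqrt{4\pi D}}\,dz .
$$
\end{corollary}

\section{Growth rates from matrix re--factorization}

\subsection{Stationary lines}

For $M\in GL_2(\mathbb C)$ and lines $\xi,\eta\in\mathbb{CP}^1$, represented by unit vectors, put
$$
d(M)=\log\frac{\|M\|^2}{|\det M|},\quad
\beta(M,\xi)=\log\frac{\|M\xi\|^2}{|\det M|},\quad
\theta(\xi,\eta)=-\log|\det(\xi,\eta)|^2 .
$$
Here $\|M\|$ is the operator norm, and $e^{-\theta/2}$ is the chordal distance. The function $\beta$ is a cocycle, $|\beta|\le d$, and
\begin{equation}\label{two}
\beta(M,\xi)+\beta(M,\eta)=\theta(M\xi,M\eta)-\theta(\xi,\eta).
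\end{equation}
Write $\beta=\beta(M,\xi)$, $\theta=\theta(\xi,\eta)$ and $\theta'=\theta(M\xi,M\eta)$. Expanding vectors in the basis $\xi,\eta$ writes $M/\sqrt{\det M}$ as a sum of two matrices of rank one, with norms $P=e^{(\theta+\beta)/2}$ and $P'=e^{(\theta'-\beta)/2}$. Therefore
\begin{equation}\label{norm}
\bigl|e^{d(M)/2}-\max(P,P')\bigr|\le\min(P,P').
\end{equation}

If $M(\zeta)$ is holomorphic and invertible, then $d(M(\zeta))$ is subharmonic. The matrix $L_\mu/\sin(\zeta-\bar\mu)$ is bounded in the upper half--plane and unitary on the real axis. By the maximum principle, $d(L_\mu(S;\zeta))\le G(\mu,\zeta)$.

From now on the spins in a product are independent and uniform. Let $\pi_y$ be the law of $[v_y(S)]$. In terms of $r=|v_2/v_1|^2$, its density with respect to the uniform law on $\mathbb{CP}^1$ is
$$
\frac{\sinh2y}{2y}\,\frac{(1+r)^2}{1+r^2+2r\cosh2y}\le e^{2y}.
$$
Thus, for every $\xi$,
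\begin{equation}\label{tail}
\pi_y\{\eta:\theta(\xi,\eta)>2y+s\}\le e^{-s}.
\end{equation}
The function $f(\xi)=-\int_{\mathbb{CP}^1}\theta(\xi,\eta)\,\pi_y(d\eta)$ is smooth, and $|f|\le2y+1$. For matrices evaluated at $\zeta$ we use the corrected cocycle
$$
q(M,\xi)=\beta(M,\xi)+f(M\xi)-f(\xi).
$$

\begin{prop}\label{stat}
Let $\zeta,\zeta',\nu$ be distinct in $\cH$.

(i) The law $\pi_y$ is stationary for the random map $L_\nu(S;\zeta)$ and for its inverse.

(ii) There is a coupling of $\pi_y$ and $\pi_{y'}$, independent of $\nu$, which is stationary for the pair $(L_\nu(S;\zeta),L_\nu(S;\zeta'))$.

(iii) $\E\,q(L_\nu(S;\zeta),\xi)$ does not depend on $\xi$.
\end{prop}

\begin{proof}
Use $\zeta$ and $\zeta'$ as parameters of two auxiliary factors, and put $M=L_\zeta(S_2)L_{\zeta'}(S_1)$. Two applications of Proposition \ref{refac} give $L_\nu(S)M=M'L_\nu(S')$, where $M'$ has the law of $M$. So the law of the pair of images of $M(\zeta)$ and $M(\zeta')$ is stationary. Its first marginal is $\pi_y$ by (\ref{rank}). Its second is $\pi_{y'}$, as we see by re--factorizing $M$. Since $L_\nu(S)^{-1}$ is proportional to $L_\nu(-S)$, this proves (i) and (ii).

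Let $\eta$ have law $\pi_y$ and be independent of $L=L_\nu(S;\zeta)$. Apply (\ref{two}) to $\xi$ and $L^{-1}\eta$ and take expectations. By (i) we obtain $\E\,q(L,\xi)=-\E\,\beta(L,L^{-1}\eta)$.
\end{proof}

\subsection{Means and covariances}

The following identity describes the collision of two Casimirs. It is proved in the appendix.

\begin{prop}\label{fusion}
Let $\nu=a+ib$ and $M_*=\sin(\zeta-\nu)\sin(\zeta-\bar\nu)I$. Let $F$ be smooth on a neighbourhood in $\cP_2$ of the set of products $L_\nu L_\nu$, with $F(M_*)=0$. Then the function $e(\delta)=\E\,F(L_{\nu-\delta}(S_2)L_{\nu+\delta}(S_1))$ of the complex variable $\delta$ satisfies $\Delta e(0)=2e(0)/b^2$.
\end{prop}

\begin{prop}\label{cov}
Let $(\xi,\xi')$ have the law in Proposition \ref{stat}(ii) and be independent of $S$. Put $q=q(L_\nu(S;\zeta),\xi)$ and $q'=q(L_\nu(S;\zeta'),\xi')$. Then
\begin{equation}\label{covf}
\E q=\Gamma(\nu,\zeta),\qquad
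\mathrm{Cov}(q,q')=\frac1\pi\int V\,\Gamma(\nu,\cdot)\,\Gamma(\zeta,\cdot)\,\Gamma(\zeta',\cdot).
\end{equation}
\end{prop}

\begin{proof}
Regard $g=\E q$, $g'=\E q'$ and $c=\mathrm{Cov}(q,q')$ as functions of $\nu\in\cH\setminus\{\zeta,\zeta'\}$. The two smooth functions
$$
M\mapsto\E\,q(M(\zeta),\xi),\qquad M\mapsto\E\bigl[q(M(\zeta),\xi)\,q(M(\zeta'),\xi')\bigr]
$$
vanish at $M_*$. Let the subscripts $1,2$ denote values at $\nu\pm\delta$. By the cocycle property and Proposition \ref{stat}, the corresponding functions $e(\delta)$ are
$$
g_1+g_2,\qquad c_1+c_2+(g_1+g_2)(g_1'+g_2').
$$
Proposition \ref{fusion} therefore gives
$$
(V-\Delta)g=(V-\Delta)g'=0,\qquad(V-\Delta)c=2Vgg'.
$$

Since $d\le G$, the variable $q$ is bounded for $\nu$ away from $\zeta$. Near $\zeta$ it equals $\log\|L\xi\|^2-\log|\nu-\zeta|+O(1)$, and the first term is bounded in $L^1$ because $\pi_y$ has bounded density. Hence $g-\Gamma(\cdot,\zeta)$ and $c$ are bounded. The integral in (\ref{covf}) is also bounded in $\nu$. Indeed $\Gamma(\nu,\cdot)\le G(\nu,\cdot)$, and the product of the other factors has logarithmic singularities, is bounded near the real axis and is $O(y^{-4})$ at infinity.

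A bounded solution of $(V-\Delta)F=0$ off a finite subset of $\cH$ vanishes. Its singularities are removable, and the maximum principle gives $|F|\le\varepsilon(y^2+y^{-1})$ for every $\varepsilon>0$. This identifies first $g$ and $g'$, and then $c$.
\end{proof}

\subsection{The cocycle on the lattice}\label{lattice}

Call a doubly infinite up--right path \emph{admissible} if it differs from the initial staircase in finitely many edges. Every finite up--right path lies in an admissible one. An admissible path is reached by finitely many applications of (\ref{fact}), so its spins are independent and uniform.

Fix $\zeta\ne\mu_\pm$. Let $M$ be a product of $n$ consecutive factors on such a path, and let $\eta$ be a line independent of them. By Propositions \ref{stat}(iii) and \ref{cov}, $q(M,\eta)$ is a martingale with bounded increments plus a drift of at least $n\min\gamma_\pm$. By Azuma's inequality and (\ref{two}), $M$ brings any two such lines exponentially close, except with exponentially small probability.

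Hence a line transported from the far left to a vertex $p$ converges almost surely to a limit $\xi_p^+(\zeta)$. Transport from the far right gives $\xi_p^-(\zeta)$. The holonomy from $p$ to $p'$ maps $\xi_p^\pm$ to $\xi_{p'}^\pm$. On any admissible path through $p$, the line $\xi_p^+$ depends only on the spins before $p$, and $\xi_p^-$ only on those after $p$. So they are independent, each with law $\pi_y$. The pair $(\xi_p^+(\zeta),\xi_p^+(\zeta'))$ has the law in Proposition \ref{stat}(ii).

For a vertex $p$ and an edge $e$ starting at $p$, with Lax matrix $L_e$, define the following random functions on $\cH$:
$$
\theta_p=\theta(\xi_p^+,\xi_p^-),\qquad f_p=f(\xi_p^+),\qquad q_e=q(L_e,\xi_p^+).
$$
Let $\gamma_e\in\{\gamma_+,\gamma_-\}$ be the mean of $q_e$. Along an admissible path the $q_e-\gamma_e$ are martingale differences. For real $\varphi\in C_c^\infty(\cH)$ put
$$
Y_e(\varphi)=\int(q_e-\gamma_e)(\Delta-V)\varphi .
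$$
By (\ref{green}) and (\ref{covf}), these variables have the covariance of a white noise:
\begin{equation}\label{white}
\E\,Y_e(\varphi)Y_e(\varphi')=8\pi\int y^{-2}\gamma_e\,\varphi\varphi' .
\end{equation}

The $q_e$ are the increments of a function on the vertices which vanishes at the origin. We fix $t$ and use the subscript $*$ for the vertex $(-t,t)$. We use the subscript $x$ for the vertex $x$ of the initial staircase and for the edge that follows it. Let $B_x$ and $B$ be the values of this function at $x$ and at $*$. Passing through $(-t,0)$, we write $B$ as a sum of $q_e$ over $t$ consecutive vertical edges minus a sum over $t$ consecutive horizontal edges. Thus $B-tm$ is a difference of two martingales of length $t$.

Finally, let $d_x(\zeta)$ be the value of $d$ on the holonomy from $x$ to $*$. It is subharmonic off $\mu_\pm$. The value of $\beta$ for this holonomy at $\xi_x^+$ is
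\begin{equation}\label{beta}
B-B_x+f_x-f_* .
\end{equation}

\section{Reduction to a Random Shift}

\subsection{Estimates}

Fix a large integer $K$ and put $H=t^{1/(2K)}$. The exponents $C$ in $H^C$ below do not depend on $K$, and $t$ is large depending on $K$. Let
$$
\Omega=\{\zeta\in\cH:\ H^{-1}\le y\le2KH,\ \ \mathrm{dist}(\zeta,\mu_\pm)\ge H^{-1}\}.
$$
On $\Omega$ we have $\gamma_\pm\ge cH^{-2}$, the first two derivatives of $\gamma_\pm$ are at most $H^C$, and $q_e,f_p=O(H)$.

We write $U\prec R$, or $U=O_\prec(R)$, if for all $\varepsilon,N>0$ the probability that $|U|>t^\varepsilon R$ is $O(t^{-N})$, uniformly in $\zeta$ and in the lattice indices. Such bounds hold simultaneously for polynomially many indices, and so also for a random choice among them. They may be integrated in $\zeta$. Indeed, all our integrands have second moments polynomial in $t$, so by Fubini's theorem the exceptional values of $\zeta$ contribute $O_\prec(t^{-N})$ for every $N$.

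Azuma's inequality, together with (\ref{norm}), (\ref{tail}) and (\ref{beta}), gives on $\Omega$
\begin{gather}
B-tm\prec H\sqrt t,\qquad B_x-B_{x'}-(x-x')\gamma\prec H\sqrt{|x-x'|},\label{az}\\
\theta_p\prec H,\qquad d_x-|B-B_x|\prec H,\qquad|B-B_x|\le d_x+O(H).\label{dB}
\end{gather}

\begin{prop}\label{local}
On an admissible path, let $\ell$ be one of $\theta_p,f_p,q_e$. There is a function $\ell^\flat$ on $\Omega$, depending only on the spins within distance $H^C$ along the path, such that $|\ell^\flat|\le H^C$, the measure $\Delta\ell^\flat$ has total variation at most $H^C$, and $\E|\ell-\ell^\flat|^2\le e^{-H}$ at each point of $\Omega$.
\end{prop}

\begin{proof}
Let $M$ and $M'$ be the products of the $n=\lceil H^{10}\rceil$ factors before and after $p$, normalized to determinant one. Define $\theta_p^\flat$ as the average of $\theta(M\eta,M'^{-1}\eta')$ over independent uniform lines $\eta,\eta'$. Up to an additive constant it is a signed sum of the averages of
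$$
\log\|M\eta\|^2,\qquad\log\|M'^{-1}\eta\|^2,\qquad\log\|M'M\eta\|^2.
$$
These are subharmonic and $O(nH)$ on the $(2H)^{-1}$--neighbourhood of $\Omega$. Testing against a cutoff function shows that their Laplacians have mass at most $H^C$ on $\Omega$.

By the contraction in section \ref{lattice}, the lines $M\eta$ and $M'^{-1}\eta'$ are within $e^{-cH^8}$ of $\xi_p^+$ and $\xi_p^-$, except with probability $e^{-cH^4}$. By (\ref{tail}), $\theta_p\le H^2$ except with probability $e^{-H^2/2}$. This proves the approximation for $\theta_p$.

The function $-f_p$ is the conditional expectation of $\theta_p$ given the spins before $p$. We define $f_p^\flat$ from $\theta_p^\flat$ in the same way. For $q_e$ it remains to replace $\beta(L_e,\xi_p^+)$ by the average of $\beta(L_eM,\eta)-\beta(M,\eta)$, to which the same arguments apply.
\end{proof}

\begin{rem}\label{hoeff}
Let $\varphi$ be supported in $\Omega$, with $C^2$ norm polynomial in $t$. Up to an error smaller in $L^2$ than every power of $t$, the integral $\int\ell\,\Delta\varphi$ is a function of $H^C$ consecutive spins bounded by $H^C\sup|\varphi|$.

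Consider $O(t)$ such local variables, one for each site of a path, each bounded by $R$. Their sum differs from its mean by $O_\prec(H^CR\sqrt t)$. To see this, split it into $H^C$ sums of independent terms and use Hoeffding's inequality.
\end{rem}

\subsection{The frozen profile}

Let $\langle F\rangle_y$ be the mean of $F$ over the circle of height $y$. For $y\ge\rho+1$ the function $d_x$ is bounded and subharmonic, so $\langle d_x\rangle_y$ is non--increasing. By (\ref{char}),
\begin{equation}\label{limit}
\lim_{y\to\infty}d_x=2\rho\,|h(0,t)-h(x,0)|.
\end{equation}

\begin{prop}\label{frozen}
There is a random integer $X\prec H^2\sqrt t$ such that $\langle d_X\rangle_{KH}\prec H^4$. In particular $h(0,t)-h(X,0)\prec H^4$.
\end{prop}

\begin{proof}
Let $F\ge0$ be bounded, continuous and subharmonic on $\{y\ge y_0\}$, with $\langle F\rangle_{y_0}\le R$. We first show that on the circle of height $y_0+H$
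\begin{equation}\label{osc}
F\le2R,\qquad\langle\,|F-\langle F\rangle|\,\rangle=O(R/H).
\end{equation}
Write $F$ as the Poisson integral of its boundary values minus a Green potential. On this circle the Poisson integral is $\langle F\rangle_{y_0}(1+O(e^{-2H}))$, and the potential has mean at most $R$. The Green function with pole $a+i(y_0+b)$ restricts to the circle as
$$
2\min(H,b)+\sum_{k\ge1}\frac{e^{-2k|H-b|}-e^{-2k(H+b)}}k\cos2k(\lambda-a).
$$
The series has $L^2$ norm $O(1)$ for $b\ge H/2$ and $O(be^{-H})$ otherwise. In both cases this is $O(1/H)$ times the constant term, which proves (\ref{osc}).

Put $R_j=H^{K+2-j}$. For $1\le j\le K-2$ we construct $x_j\prec H^{K+2}$ with $\langle d_{x_j}\rangle_{jH}\prec R_j$. By (\ref{large}), (\ref{az}) and (\ref{dB}) we can take $x_1=0$.

Suppose that $x_j$ is given, with $j\le K-3$. Then $R_j\ge H^5$, so $H\sqrt{HR_j}\le R_{j+1}$. Put
$$
R=R_j+\langle d_{x_j}\rangle_{jH},\qquad\bar\gamma=\frac{2\rho^2}{3(j+1)H},\qquad x'=x_j-\lceil4R/\bar\gamma\rceil .
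$$
We have $x'-x_j\prec HR_j$, and hence $\langle d_{x'}\rangle_{jH}\prec R_j$.

We now work on the circle of height $(j+1)H$. There $B-B_{x_j}\ge-3R$, by (\ref{osc}) and (\ref{dB}). By (\ref{az}) and the choice of $x'$, the negative part of $B-B_{x'}$ has mean $O_\prec(R_{j+1})$. Thus $\langle|d_{x'}-(B-B_{x'})|\rangle\prec R_{j+1}$. Applying (\ref{osc}) to $d_{x'}$ we obtain
$$
\langle|B-B_{x'}-c|\rangle\prec R_{j+1},\qquad c=\langle d_{x'}\rangle\prec R_j .
$$
Take $x_{j+1}=x'+\lfloor c/\bar\gamma\rfloor$. By (\ref{az}) and (\ref{dB}) it has the required property.

Finally put $X=x_{K-2}$, and use the monotonicity of the means and (\ref{limit}).
\end{proof}

\begin{rem}\label{crude}
The initial height is a random walk with bounded centred steps. Since $K$ is arbitrary, Proposition \ref{frozen} already gives $J(t)\prec t^{1/4}$.
\end{rem}

\section{Fluctuations of the shift}

\subsection{Comparison with the initial staircase}

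Fix a smooth non--increasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. Put $\Psi=y^2\chi(y/KH)$. The function $(\Delta-V)\Psi$ is bounded and supported in $KH\le y\le2KH$. By (\ref{large}) and integration by parts,
$$
\int\gamma_\pm(\Delta-V)\Psi=-2\pi\rho^2 .
$$
In this region Proposition \ref{frozen}, (\ref{dB}) and (\ref{az}) allow us to replace $B$ by $B_X$ and then by $X\gamma$. Hence
$$
\int B(\Delta-V)\Psi=-2\pi\rho^2X+O_\prec(H^5t^{1/4}).
$$

Multiply $\Psi$ by a smooth cutoff which vanishes within distance $2/H$ of the real axis and of $\mu_\pm$, and equals $1$ beyond distance $3/H$. The result $\psi\ge0$ is supported in $\Omega$ and has $C^2$ norm at most $H^C$. Formula (\ref{white}) extends to $\Psi-\psi$, because $(\Delta-V)(y^2\chi(y/\varepsilon))\to0$ in $L^1$ as $\varepsilon\to0$. Since $m$ integrates to zero against both $(\Delta-V)\Psi$ and $(\Delta-V)\psi$, we obtain
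\begin{equation}\label{XB}
-2\pi\rho^2X=\int B(\Delta-V)\psi+\mathcal R+O_\prec(H^5t^{1/4}),
\end{equation}
where $\E\mathcal R^2=O\bigl(t\int y^{-2}\gamma(\Psi-\psi)^2\bigr)=o(t)$.

We now express the integral in (\ref{XB}) through the initial spins. Let $u=m/\gamma$, so that $|u|\le2$. The means of $B(\zeta)$ and $B_x(\zeta)$ agree near $x=tu(\zeta)$. For $\omega\in\mathbb R$ put
$$
\Theta_x^\omega(\zeta)=\chi\Bigl(\frac{x-tu(\zeta)-\omega}{t^{1/4}}\Bigr),\qquad
\cM(\psi,\omega)=\sum_xY_x\bigl(\psi\,(\Theta_x^\omega-1_{x<0})\bigr).
$$

\begin{prop}\label{lin}
If $K$ is large enough, then with probability at least $1-t^{-1/4}$
$$
\Bigl|\int B(\Delta-V)\psi-\cM(\psi,0)\Bigr|\le t^{0.499}.
$$
\end{prop}

\begin{proof}
We take $K$ so large that each of the finitely many factors $H^C$ in this section is at most $t^{0.0001}$. Put $\epsilon=t^{-0.01}$. Write $\psi$ as a sum of at most $H^C\epsilon^{-2}$ smooth functions $\psi_j\ge0$. Each is supported in a disc of radius $\epsilon$ contained in $\Omega$, with centre $\zeta_j$, and has $C^2$ norm at most $H^C\epsilon^{-2}$.

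\emph{Step 1: the sign of $B-B_x$.} Put $Z=B-tm$ and $Z_x=B_x-\E B_x$. Let $\zeta$ lie in the $j$-th disc, and put $U_e=(q_e-\gamma_e)(\zeta)-(q_e-\gamma_e)(\zeta_j)$. By (\ref{covf}),
$$
\E U_e^2=\frac1\pi\int V\gamma_e\,\bigl(\Gamma(\zeta,\cdot)-\Gamma(\zeta_j,\cdot)\bigr)^2\le H^C\epsilon .
$$
Here we used that $V\gamma_e$ is integrable and that, by (\ref{green}), $|\nabla_\zeta\Gamma(\zeta,\mu)|\le H^C(1+\mathrm{dist}(\zeta,\mu)^{-1})$ for $\zeta\in\Omega$. Along an up--right path of length $O(t)$, Proposition \ref{local} and Remark \ref{hoeff} give $\sum U_e^2\prec H^C\epsilon t$. Burkholder's inequality, with arbitrarily large exponent, then gives
$$
Z(\zeta)-Z(\zeta_j)\prec H^Ct^{0.495},\qquad Z_x(\zeta)-Z_x(\zeta_j)\prec H^Ct^{0.495}\quad(|x|\le3t).
$$
Let $n_j=\lfloor tu(\zeta_j)\rfloor$ and
$$
\omega_j=\frac{Z(\zeta_j)-Z_{n_j}(\zeta_j)}{\gamma(\zeta_j)}\prec H^C\sqrt t .
$$
If $|x-tu(\zeta)|\le t^{0.502}$, then $|x-n_j|\le H^C\epsilon t$. Using (\ref{az}) to replace $Z_x$ by $Z_{n_j}$, we find for such $x$
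\begin{equation}\label{sign}
B(\zeta)-B_x(\zeta)=\gamma(\zeta)\bigl(tu(\zeta)+\omega_j-x\bigr)+O_\prec(H^Ct^{0.495}).
\end{equation}

\emph{Step 2: deterministic shifts.} Let $\mathcal G$ be the set of integer multiples of $t^{0.496}$ of modulus at most $t^{0.501}$. For $\omega\in\mathcal G$ put $k_x^\omega=\Theta_{x-1}^\omega-\Theta_x^\omega$. These weights are non--negative and $O(t^{-1/4})$, and their sum over $x$ is $1$. They vanish unless $|x-tu-\omega|\le2t^{1/4}$. Since $(\Delta-V)\gamma_\pm=0$ on $\Omega$, summation by parts gives
\begin{equation}\label{parts}
\sum_x\int B_x\,\Delta(\psi_jk_x^\omega)=\cM(\psi_j,\omega)+\int V\psi_j\sum_xk_x^\omega B_x .
\end{equation}

By (\ref{white}) and the orthogonality of martingale differences, $\cM(\psi_j,\omega)-\cM(\psi_j,0)$ has second moment at most $H^C(|\omega|+1)$. There are at most $H^Ct^{0.025}$ pairs $(j,\omega)$. By Chebyshev's inequality, except with probability $H^Ct^{-0.274}$,
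\begin{equation}\label{cheb}
|\cM(\psi_j,\omega)-\cM(\psi_j,0)|\le t^{0.4}\quad\text{for all }j\text{ and all }\omega\in\mathcal G .
\end{equation}

For $\ell=\theta$ or $\ell=f$ we also have
\begin{equation}\label{bdry}
\sum_x\int\ell_x\,\Delta(\psi_jk_x^\omega)\prec H^Ct^{1/4},\qquad\int\ell_*\,\Delta\psi_j\prec H^C .
\end{equation}
Indeed, $\E\ell_x$ does not depend on $x$, so the first expression has mean $\int\E\ell_0\,\Delta\psi_j=O(H^C)$. Its fluctuation is bounded by Remark \ref{hoeff}. The second bound follows from $\ell_*\prec H$.

\emph{Step 3: subharmonicity.} Choose $\omega^\pm\in\mathcal G$ with
$$
t^{0.496}\le\pm(\omega^\pm-\omega_j)\le2t^{0.496}.
$$
On the support of $\psi_jk_x^{\omega^-}$, formula (\ref{sign}) gives $B-B_x\ge t^{0.4}$, apart from exceptional $\zeta$. By (\ref{norm}) and (\ref{beta}), we then have
$$
d_x=B-B_x+f_x+\theta_x-f_*+O(e^{-t^{1/3}}).
$$
Since $d_x$ is subharmonic, $\int d_x\,\Delta(\psi_jk_x^{\omega^-})\ge0$. Sum over $x$ and use (\ref{parts}) and (\ref{bdry}). The result is
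$$
\int B(\Delta-V)\psi_j\ge\cM(\psi_j,\omega^-)+\int V\psi_j\sum_xk_x^{\omega^-}(B_x-B)-O_\prec(H^Ct^{1/4}).
$$
On the support of $\psi_jk_x^{\omega^+}$ we have instead $B-B_x\le-t^{0.4}$, and
$$
d_x=B_x-B-f_x+f_*+\theta_*+O(e^{-t^{1/3}}).
$$
This gives the opposite inequality, with $\omega^+$ in place of $\omega^-$.

By (\ref{sign}), in both inequalities the integral on the right is $O_\prec(H^Ct^{0.496}\int\psi_j)$. We apply (\ref{cheb}) and sum over $j$. The total error is $O_\prec(H^Ct^{0.496}+H^Ct^{0.42})$.
\end{proof}

\subsection{The limit law}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{XB}) and Proposition \ref{lin},
\begin{equation}\label{XM}
X=-\frac1{2\pi\rho^2}\sum_xY_x(\varphi_x)+o(\sqrt t)\quad\text{in probability},
\end{equation}
where $\varphi_x=\psi\,(\Theta_x^0-1_{x<0})$.

Take finitely many points $(z_i,\alpha_i)$ with $\alpha_i>0$, and let $(x_i,t_i)$ be the corresponding positions and times. The model is invariant under even translations. So Proposition \ref{frozen} gives shifts $X_i$ with
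\begin{equation}\label{hX}
h(x_i,t_i)=h(x_i+X_i,0)+o(T^{1/4})\quad\text{in probability}.
\end{equation}
Each $X_i$ satisfies (\ref{XM}) with translated test functions $\varphi_x^i$. For fixed $\zeta$, and apart from $O(\sqrt T)$ values of $x$, $\varphi_x^i$ equals $\psi^i\,\mathrm{sign}(u)$ for $x$ between $0$ and $t_iu$ and vanishes otherwise. Moreover $0\le\psi^i\le y^2$, and $\psi^i\to y^2$ almost everywhere. Hence (\ref{white}) and dominated convergence give
$$
\frac1T\sum_x\E\,Y_x(\varphi_x^i)Y_x(\varphi_x^k)\longrightarrow
8\pi\min(\alpha_i,\alpha_k)\int y^2|m|=(2\pi\rho^2)^2\,2D\min(\alpha_i,\alpha_k).
$$

We use McLeish's theorem \cite{MCL}: if an array of martingale differences $U_x$ satisfies $\E\max U_x^2\to0$, and $\sum U_x^2\to\sigma^2$ in probability, then $\sum U_x$ converges in law to $N(0,\sigma^2)$. By Remark \ref{hoeff}, each $Y_x(\varphi_x^i)$ is, up to a negligible error, a local variable bounded by $H^C$. So both hypotheses hold for every linear combination of the arrays $T^{-1/2}Y_x(\varphi^i_x)$. Therefore $(X_i/\sqrt T)_i$ converges in law to $(\sqrt{2D}\,W'(\alpha_i))_i$.

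The terms with $|x|\le2T^{3/5}$ contribute variance at most $H^CT^{3/5}=o(T)$. The local approximations of the remaining terms are independent of the spins with $|x|\le T^{3/5}$. These spins have $\E(S^3)^2=1/3$. By Donsker's theorem, $T^{-1/4}h(\lfloor z\sqrt T\rfloor,0)$ converges to $W(z)/\sqrt3$ in the locally uniform topology, jointly with the shifts, and $W$ is independent of $W'$. Together with (\ref{hX}) this proves the convergence in law, including at points with $\alpha=0$.

For the moments it suffices to treat $z=0$, because $h(\cdot,t)$ is a random walk with bounded centred steps. By (\ref{XB}), Proposition \ref{lin} and Chebyshev's inequality,
$$
\mathbb P(|X|>R\sqrt t)=O(R^{-2}+t^{-1/4}).
$$
The probability that $|h(x,0)|>st^{1/4}$ for some $|x|\le R\sqrt t$ is at most $4e^{-s^2/2R}$. With $R=s^{2-\varepsilon}$ we get, for $s\ge1$,
$$
\mathbb P(|J(t)|>2st^{1/4})=O(s^{-4+2\varepsilon}+t^{-1/4}).
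$$
We also have $|J(t)|\le2t$, and $J(t)\prec t^{1/4}$ by Remark \ref{crude}. So all moments of $t^{-1/4}J(t)$ of order less than four are bounded, which gives uniform integrability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The statements about $J$ are the case $z=0$, $\alpha=1$. Put $U(n)=\E\,h(2n,t)^2$. Translation invariance gives
$$
2C(n,t)=U(n+1)-2U(n)+U(n-1).
$$
By the theorem, $t^{-1/2}U(\lfloor z\sqrt t/2\rfloor)\to\frac13\E|z+\sqrt{2D}N_1|$, and the convergence is locally bounded in $z$. After two summations by parts, the sum in the corollary tends to
$$
\frac13\int_{\mathbb R}\E|z+\sqrt{2D}N_1|\,F''(z)\,dz=\frac23\,\E F(\sqrt{2D}N_1).\qedhere
$$
\end{proof}

\begin{rem}
Formula (\ref{D}) can be written as
$$
2D=\int\frac{\gamma}{2\pi y^2}\;|u|\;\Bigl(\frac{2y^2}{\rho^2}\Bigr)^2 .
$$
In the kinetic picture of \cite{GV}, the three factors are the density of solitons with eigenvalue $\zeta$, their speed, and the square of the shift that one of them gives to the spin pattern. The proof does not use this interpretation.
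\end{rem}

\section{Conclusion}

Re--factorization with auxiliary Casimirs gave the stationary laws of the Lax cocycle, and the collision of two Casimirs gave its mean and covariance. Subharmonicity in the spectral parameter turned these static data into the scaling limit of the magnetization.

The result is restricted to discrete time, infinite temperature and zero field. The convergence of the correlation function is weak, and we have not shown that its second moment converges, as the Green--Kubo formula for $D$ would require. We expect Theorem \ref{main} to hold for Sklyanin's continuous--time chain, with $\gamma_+-\gamma_-$ replaced by a multiple of $\partial_\lambda\Gamma(i\rho,\cdot)$. We do not know how to extend the argument to the quantum XXZ chain.

\appendix
\section{Proof of Proposition \ref{fusion}}

The Liouville measure $dA_1\,d\phi_1\,dA_2\,d\phi_2$ for the parameters $\nu\pm\delta$ has total mass $(4\pi)^2(b^2-(\mathrm{Im}\,\delta)^2)$. So, up to a constant factor, the integral of $F$ over the corresponding set of products is
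$$
I_F(\delta)=\bigl(b^2-(\mathrm{Im}\,\delta)^2\bigr)\,e(\delta).
$$
Since $\Delta I_F(0)=b^2\Delta e(0)-2e(0)$, we must show that $\Delta I_F(0)=0$.

At $\delta=0$ the product $M=L_\nu(S_2)L_\nu(S_1)$ equals $M_*$ exactly when $S_2=-S_1$. By (\ref{rank}), $\|M(\nu)\|$ is comparable to $|S_1+S_2|$. So the pairs with $\|M-M_*\|\le\varepsilon$ have measure $O(\varepsilon^2)$. Cut $F$ off smoothly to this ball. Since $F(M_*)=0$, the result has $C^2$ norm $O(1/\varepsilon)$, and differentiation under the expectation shows that it contributes $O(\varepsilon)$ to $\Delta I_F(0)$. By a partition of unity, it remains to treat $F$ supported near one product $M_0\ne M_*$.

The matrix $M_0(\nu)$ has rank one. Assume that its entry $(k,2)$ is non--zero; the case of the first column is the same. For $M$ near $M_0$, let $l(\zeta)=l_0+l_1(\zeta-\nu)$ be the remainder of $-M_{k1}/M_{k2}$ modulo $(\zeta-\nu)^2-\delta^2$. Then $l=(l_0,l_1)\in\mathbb C^2$ is a smooth function of $(M,\delta^2)$. If $M=L_{\nu-\delta}L_{\nu+\delta}$, its determinant is divisible by this quadratic, and hence
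\begin{equation}\label{interp}
M(\zeta)\begin{pmatrix}1\\ l(\zeta)\end{pmatrix}\equiv0\pmod{(\zeta-\nu)^2-\delta^2}.
\end{equation}

Let $M'\in\cP_2$ be another solution of (\ref{interp}). Then $M'M^{-1}$ has no poles at $\nu\pm\delta$, and by symmetry it is entire. It is bounded, so it is a constant, necessarily of the form $\mathrm{diag}(c,\bar c)$. Thus the real linear system (\ref{interp}) has a two--dimensional space of solutions. The product $M$ is the only solution for which the limit of $M/\sin^2(\zeta-a)$ as $y\to+\infty$ has a positive first entry and determinant one.

Choose a maximal independent set of the equations (\ref{interp}) at $M_0$. Together with this normalization, they define a smooth function $\mathbf M(\delta^2,l)$ such that $M=\mathbf M(\delta^2,l)$ for all products near $M_0$.

At $\delta=0$ the spins are recovered smoothly from the kernel and the image of $M(\nu)$. So the map $(S_1,S_2)\mapsto l$ is an immersion between manifolds of dimension four, and $l$ is a system of local coordinates for all small $\delta$. By (\ref{skl}), the brackets of these coordinates are smooth functions of $(M,\delta^2)$, and therefore of $(\delta^2,l)$. The same is then true of the density of the Liouville measure in these coordinates. Hence $I_F$ is a smooth function of the complex variable $\delta^2$, and its Laplacian in $\delta$ vanishes at $0$. \qed

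\end{document}
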